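# Curie temperature of quantum Heisenberg ferromagnets with long-range interactions near the marginal exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

Quantum Heisenberg ferromagnets with exchange $J_0r^{-p}$ in dimensions $d=1,2$ are studied near $p=2d$, for every fixed spin $S$ and without approximation. For the chain we prove that the Curie temperature is asymptotic to $(\pi^2/2)J_0S^2(2-p)$ as $p\uparrow2$, and that the spontaneous magnetization approaches $S(1-T/T_c)^{1/2}$. The Green's function and modified spin-wave estimates of $T_c$ are therefore off by factors $2(S+1)/(3S)$ and $2$. In two dimensions we prove $T_c\le CJ_0/\ln[1/(4-p)]$, which excludes the jump of $T_c$ reported at $p=4$.

## I. INTRODUCTION

Exchange decaying as $r^{-p}$ can order an isotropic magnet in one or two dimensions, where short-range exchange cannot [1]. Dyson [2] established order in the long-range Ising chain by following block spins from one scale to the next. The classical Heisenberg model orders for $d<p<2d$ by reflection positivity [3]. For the classical chain, Kosterlitz's renormalization-group calculation [4] predicts a critical temperature linear in $2-p$. Bleher and Major [5] controlled a marginal flow of this kind in hierarchical vector models.

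The quantum ferromagnet is harder because it is not reflection positive [6]. It has no spontaneous magnetization for $p\ge2d$ [7]. Its ordering for nearest-neighbor exchange in $d\ge3$ was proved only in 2026 [8]. The leading low-temperature free energy for long-range exchange in $d=2$ was obtained in the same year [9]. Neither work locates a Curie temperature.

Nakano and Takahashi estimated that temperature by modified spin-wave theory [10] and by Tyablikov's decoupling of the Green's function [11]. For the chain near $p=2$, these methods give $\pi^2J_0S^2(2-p)$ and $\pi^2J_0S(S+1)(2-p)/3$, respectively. In two dimensions they reported that $T_c$ jumps to zero at $p=4$. Both methods are uncontrolled approximations.

In this paper we treat the same model rigorously. On the torus $\Lambda=(\mathbb Z/N\mathbb Z)^d$, with $J_0=k_B=1$, the Hamiltonian is

$$
\mathcal H=\sum_{\{x,y\}}J_{xy}(S^2-\mathbf S_x\cdot\mathbf S_y)-h\sum_xS^3_x,\qquad J_{xy}=|x-y|^{-p}. \tag{1.1}
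$$

Let $Z=\operatorname{Tr}e^{-\beta\mathcal H}$ and $P(h)=\lim_NT|\Lambda|^{-1}\ln Z$. The spontaneous magnetization is $M=P'(0+)$. We do not assume that $M$ is monotone in $T$, so we define both $T_c^-=\inf\{T:M=0\}$ and $T_c^+=\sup\{T:M>0\}$. For every $S$ we prove, in one dimension,

$$
\lim_{p\uparrow2}\frac{T_c^\pm}{2-p}=\frac{\pi^2}{2}S^2, \tag{1.2}
$$

$$
\lim_{p\uparrow2}\ \sup_{T>0}\left|M^2-\Big(S^2-\frac{2T}{\pi^2(2-p)}\Big)_+\right|=0 . \tag{1.3}
$$

In two dimensions, for $p<4$ close to $4$, we prove

$$
T_c^+\le \frac{C}{\ln[1/(4-p)]}. \tag{1.4}
$$

Section II derives inequalities that bound, from both sides, the magnetization lost when a block is enlarged. Section III iterates them and compares the results with earlier estimates. Throughout, $\epsilon=2d-p\in[0,10^{-3}]$ and $0\le h\le1$. The positive constants $c,C$ depend only on $S$ unless indicated.

## II. METHOD

**Loop expansion.** Write each spin as the symmetric part of $2S$ spins $\frac12$. For these, $\mathbf s\cdot\mathbf s'=\frac12\mathsf P-\frac14$, with $\mathsf P$ the transposition. Write the symmetrizers as averages of permutations and expand $Z$ in the transpositions [12]. Each term is a positive weight times a product over closed loops. A loop of duration $\tau$ contributes $2\cosh(h\tau/2)$.

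Two constituents that divide a loop into durations $\tau_1,\tau_2$ have longitudinal correlation $\frac14$. Their transverse correlation is $\frac14\cosh[h(\tau_1-\tau_2)/2]/\cosh(h\tau/2)$. On different loops the first correlation is nonnegative and the second vanishes. Hence

$$
\langle S^3_xS^3_y\rangle\ge\langle S^1_xS^1_y\rangle=\langle S^2_xS^2_y\rangle\ge0. \tag{2.1}
$$

Replacing $\mathbf s\cdot\mathbf s'$ by $\mathbf s\cdot R\mathbf s'$, with $R\in SO(3)$, inserts $SU(2)$ matrices along the loops. The matrix product along a loop has determinant $1$ and norm at most $e^{h\tau/2}$. Its trace is therefore at most $2\cosh(h\tau/2)$ in modulus. This gives a diamagnetic inequality, of the kind familiar from lattice gauge theory [13]. For $0\le J'_{xy}\le J_{xy}$ and arbitrary rotations $R_{xy}$,

$$
\operatorname{Tr}\exp\Big[-\beta\mathcal H+\beta\sum_{\{x,y\}}J'_{xy}\,\mathbf S_x\cdot(R_{xy}-1)\mathbf S_y\Big]\le Z. \tag{2.2}
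$$

**A moment inequality.** The Lee–Yang theorem for this model [14] states that $\operatorname{Tr}(e^{-\beta\mathcal H}\prod_xe^{\lambda_xS_x^3})\ne0$ if $h=0$ and all $\operatorname{Re}\lambda_x>0$. This form follows from Trotter's formula and Asano contractions. Indeed, for $s\ge0$ the symbol $(1+z_1w_1)(1+z_2w_2)+s(1+z_1w_2)(1+z_2w_1)$ of $1+s\mathsf P$ has no zero in the open unit polydisc. The symmetrizers are limits of normalized products of such factors.

Let $\mathbf S_B=\sum_{x\in B}\mathbf S_x$ and $f(\lambda)=\langle e^{\lambda S_B^3}\rangle$. For $h>0$, the theorem shows that $f$ is proportional to a product of factors $e^{\lambda/2}-\zeta e^{-\lambda/2}$ with $|\zeta|\le1$. Thus $f(-\lambda)\le f(\lambda)$ for $\lambda>0$, and $\operatorname{Re}(f'/f)\ge0$ in the right half-plane. Harnack's inequality gives $(f'/f)(2\lambda)\le2(f'/f)(\lambda)$, whence $f(2\lambda)\le f(\lambda)^4$.

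Choose $\lambda>0$ with $f(\lambda)=2$. Then $\lambda^2\langle(S_B^3)^2\rangle\le2$. By the Paley–Zygmund inequality, $e^{\lambda S_B^3}\ge3/2$ with probability at least $1/64$. Therefore

$$
\langle(S_B^3)^2\rangle\le C\langle|S_B^3|\rangle^2. \tag{2.3}
$$

The case $h=0$ follows by continuity.

**Classical variables.** Let $\Pi(\Omega)$ project onto the spin coherent state in direction $\Omega$, and put $\sigma_x=(S+1)\Omega_x$. Define

$$
\operatorname{Op}(F)=\int F\prod_x(2S+1)\Pi(\Omega_x)\frac{d\Omega_x}{4\pi},\qquad \mathbb EF=\langle\operatorname{Op}(F)\rangle .
$$

The map $\operatorname{Op}$ is positive, unital and covariant under rotations of each site, and $\operatorname{Op}(\sigma_x)=\mathbf S_x$ [15]. For real $F$, $\operatorname{Op}(F)^2\le\operatorname{Op}(F^2)$. Thus $\mathbb E$ defines a probability law, and $G(r)=\mathbb E\,\sigma_0\cdot\sigma_r\ge0$ by (2.1).

For a cube $B$ of side $L$, let $[\,\cdot\,]_B$ denote the spatial average. Put $u_B=[\sigma]_B$, $\rho_B=|u_B|$ and

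$$
m_L^2=\mathbb E\rho_B^2=|B|^{-2}\langle\mathbf S_B^2\rangle+(S+1)/|B|.
$$

For any real function $\varphi$ on $B$,

$$
\mathbb E|[\varphi\sigma]_B|^2\le m_L^2\max|\varphi|^2,\qquad m_L\le C\,\mathbb E\rho_B. \tag{2.4}
$$

The first bound uses $G\ge0$. For the second, $\operatorname{Op}(|u_B^3|)$ is diagonal in the $S_x^3$ basis and dominates $\pm S_B^3/|B|$. Hence $\mathbb E\rho_B\ge\langle|S_B^3|\rangle/|B|$. Also $m_L^2\le9\langle(S_B^3)^2\rangle/|B|^2$ by (2.1), so (2.3) applies.

If $Q$ has side $nL$ and is divided into cubes $B$ of side $L$, let $v_Q$ be the average of $|u_B-u_Q|^2$. Then $\mathbb Ev_Q=m_L^2-m_{nL}^2\ge0$.

A *limit state* is a weak limit of the laws of $\sigma$ along a sequence $N\to\infty$, $h\to0$. By convexity of the pressure, some limit state has $\mathbb E\sigma_0^3\ge M$. In that state $m_L\ge M$ for all $L$.

**An exponential inequality.** Let $\beta\ge1$ and $V=\sum_{\{x,y\}\subset\Lambda'}\sigma_x\cdot W_{xy}\sigma_y$, with real matrices $W_{xy}$. Suppose $\sum_y\|W_{xy}\|\le w$ for every $x$, where $w$ is below a small constant. Write $\hat V=\operatorname{Op}(V)$. We claim

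$$
\mathbb Ee^V\le e^{C\beta w^2|\Lambda'|}\,Z^{-1}\operatorname{Tr}e^{-\beta\mathcal H+\hat V}. \tag{2.5}
$$

At the north pole, $\Pi S^-=0$ and $\Pi S^+=-[S^+,\Pi]$. So $\Pi S^\alpha$ equals $S\Omega^\alpha\Pi$ plus a combination of first derivatives of $\Pi$. Integration by parts gives

$$
\operatorname{Op}(F)S_x^\alpha=\operatorname{Op}(\sigma_x^\alpha F+D_x^\alpha F),
$$

where $D_x^\alpha$ is a smooth complex vector field on the sphere at $x$. The coefficient $\sigma^\alpha_x$ is fixed by covariance and the case $F=1$.

Apply this twice, using $|D_xV|,|D_xD_yV|\le Cw$. For $0\le s\le1$ we obtain $\operatorname{Op}(e^{sV})\hat V=\operatorname{Op}((V+r_s)e^{sV})$ with $|r_s|\le Cw^2|\Lambda'|$. The operator $O_s=e^{-s\hat V/2}\operatorname{Op}(e^{sV})e^{-s\hat V/2}$ therefore satisfies $O_s'\le Cw^2|\Lambda'|O_s$. Hence

$$
\operatorname{Op}(e^V)\le e^{Cw^2|\Lambda'|}e^{\hat V}.
$$

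Next put $A=-\beta\mathcal H$. The operator $e^{\hat V/2}e^Ae^{\hat V/2}$ is the time-ordered exponential of $\hat V+e^{s\hat V}Ae^{-s\hat V}$ over $|s|\le\frac12$. This generator has Hermitian part $\hat V+\cosh(s\operatorname{ad}\hat V)A$. Hölder's inequality and the Schatten-norm bound $\|e^K\|_q\le\|e^{(K+K^*)/2}\|_q$ [16] give

$$
\operatorname{Tr}e^Ae^{\hat V}\le\operatorname{Tr}e^{A+\hat V}\ \exp\max_s\|\cosh(s\operatorname{ad}\hat V)A-A\|.
$$

Each commutator with $\hat V$ enlarges the support of a term by at most one site. Thus $\|(\operatorname{ad}\hat V)^kA\|\le C\beta|\Lambda'|(k+1)!(Cw)^k$ for $k\ge1$. Summing over even $k\ge2$ proves (2.5).

**A Bogoliubov inequality for blocks.** Take a limit state and a cube $Q$ of side $nL$. Abbreviate $[\,\cdot\,]=[\,\cdot\,]_Q$ and $m=m_{nL}$. Let $g$ be real and supported in $Q$, with $|g|\le2$ and oscillation at most $\delta<1$ on each subcube of side $L$. Let $\bar g$ be its subcube average, and put $f=\bar g-[g]$. If $\mathbb Ev_Q<\delta^4m^2$, then

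$$
\mathbb E|[f\sigma]|^2\ge\frac{2T}{D(g)}\big([f^2]-C\delta\big)_+^2(\mathbb E\rho_Q)^2,
\qquad
D(g)=\sum_{\{x,y\}}J_{xy}(g_x-g_y)^2G(x-y). \tag{2.6}
$$

To prove this, set $A^\alpha=\sum_xg_xS_x^\alpha$, and let $\nabla^\alpha$ be the derivative along $\dot\sigma_x=g_xe_\alpha\times\sigma_x$. For a smooth real vector function $F$, covariance and Bogoliubov's inequality [1] give, in finite volume,

$$
|\mathbb E\nabla^\alpha F^\alpha|^2\le\beta\,\mathbb E(F^\alpha)^2\,\langle[A^\alpha,[\mathcal H,A^\alpha]]\rangle .
$$

The three double commutators sum to $2D(g)$ plus a term that vanishes as $h\to0$. In the limit state, therefore, $|\sum_\alpha\mathbb E\nabla^\alpha F^\alpha|^2\le2\beta D(g)\,\mathbb E|F|^2$.

Choose $F=[f\sigma]\times e$, with $e=u_Q/(\rho_Q^2+\delta^2m^2)^{1/2}$. Then

$$
\sum_\alpha\nabla^\alpha F^\alpha=-2[fg\sigma]\cdot e+r,\qquad |r|\le\frac{3\,|[f\sigma]|\,|[g\sigma]|}{\delta m}.
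$$

Since $|[f\sigma]|^2\le Cv_Q$, (2.4) gives $\mathbb E|r|\le C\delta m$. Moreover,

$$
[fg\sigma]=[f^2]u_Q+[f\bar g(\sigma-u_Q)]+[f(g-\bar g)\sigma].
$$

The last two terms have $L^2$ norm at most $C\delta m$. Finally, $u_Q\cdot e\ge\rho_Q-\delta m$, $|F|\le|[f\sigma]|$ and $m\le C\mathbb E\rho_Q$. This proves (2.6).

**Joint exponential moments.** For variables $X_Q$ attached to disjoint blocks, write $X\in\mathcal E(a,s)$ if

$$
\mathbb E\exp\sum_{Q\in\mathcal B}(X_Q-a)/s\le1
$$

for every collection $\mathcal B$ of these blocks. We use four rules.

1. The class grows with $a$ and $s$, and $X\in\mathcal E(a,s)$ implies $\mathbb EX_Q\le a$ (Jensen).
2. Both parameters add under sums (Hölder) and scale under positive multiples.
3. Averaging over disjoint groups of $n$ blocks maps $\mathcal E(a,s)$ into $\mathcal E(a,s/n)$.
4. If $X\in\mathcal E(a,s)$, then $\mathbf 1[X>a+z]\in\mathcal E(s'e^{-1/s'},s')$ with $s'=2s/z$.

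For rule 4, expand $\prod_Q(1+e^{1/s'}\mathbf 1[X_Q>a+z])$ and apply Markov's inequality to each term.

**One block step in the chain.** Let $d=1$, and let $Q$ consist of $n$ consecutive blocks of length $L$. Their spins are $u_i$, with lengths $\rho_i$ and mean length $\bar\rho$. We need an upper bound on the loss $\Delta_Q=\bar\rho-\rho_Q\ge0$. Put

$$
K_{ij}=(|i-j|+1)^{-2},\qquad U(u)=\sum_{i<j}K_{ij}(\rho_i\rho_j-u_i\cdot u_j)\ge\tfrac12(\bar\rho^2-\rho_Q^2).
$$

Let $\mathcal L$ be the Laplacian with quadratic form $\sum_{i<j}K_{ij}|\phi_i-\phi_j|^2$ and eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Since $K_{ij}\ge n^{-2}$, we have $\lambda_1\ge1/n$. Cutting $\{1,\dots,n\}$ into $k$ nearly equal intervals gives $\lambda_k\ge k/(2n)$. We first show

$$
I_n:=\frac1n\sum_{k\ge1}\frac1{\lambda_k}\le(1+o(1))\frac{\ln n}{\pi^2}\qquad(n\to\infty). \tag{2.7}
$$

Fix a small $\eta>0$. Let $0\le\chi\le1$ vanish outside $[1,n]$, equal $1$ on $[\eta n,(1-\eta)n]$, and have slope $O(1/\eta n)$. Let $\mathcal L_{\mathbb Z}$ be the same Laplacian on $\mathbb Z$. Using $\sum_iK_{ij}(\chi_i-\chi_j)^2\le C/(\eta n)$, we find

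$$
\langle\chi\phi,(\mathcal L_{\mathbb Z}+1/n)\chi\phi\rangle\le(1+\eta)\langle\phi,(\mathcal L+A/n)\phi\rangle,\qquad A=C/\eta^2.
$$

The symbol of $\mathcal L_{\mathbb Z}$ is asymptotic to $\pi|q|$ as $q\to0$. By the variational formula for a diagonal entry of an inverse, $(\mathcal L+A/n)^{-1}_{ii}\le(1+\eta+o(1))\pi^{-2}\ln n$ wherever $\chi_i=1$.

For the two end strips, delete the bonds leaving them and apply the eigenvalue bound within each strip. They contribute at most $C\eta n\ln n+Cn$ to the trace. Removing the mass $A/n$ adds at most $(A/n)\sum_{k\ge1}\lambda_k^{-2}\le CAn$. Letting $n\to\infty$ and then $\eta\to0$ proves (2.7).

We now average (2.2) over rotations, as in the method of mixtures of probability theory [17]. Fix $\delta\in(0,1)$, put $\gamma=\delta/(S+1)^2$, and take

$$
t\ge\max\{TL^{-\epsilon},(\beta/L)^{1/3}\},\qquad \beta\ge1,\qquad nt\le c. \tag{2.8}
$$

Let $\nu$ be the equal mixture of two laws on $SO(3)^n$. The first is Haar measure. In the second, $R_i$ is the rotation with vector $\sqrt t\,\zeta_i$. The three components of $\zeta$ are independent centered Gaussian vectors, orthogonal to the constants, with covariance $(\gamma/n)\mathcal L^{-2}$. Define

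$$
\Xi_Q=\int e^{[U(u)-U(Ru)]/t}\,\nu(dR),\qquad Y_Q=\ln(1+\Xi_Q).
$$

For fixed rotations, the exponent corresponds in (2.2) to $J'_{xy}=TK_{ij}/(tL^2)\le J_{xy}$ and $R_{xy}=R_i^{-1}R_j$. In (2.5) it has $w\le C/(tL)$, so the error per block $Q$ is at most $Cn\beta/(t^2L)\le Cnt\le\ln2$. Integrating the rotations independently in each block gives $\mathbb E\prod_{Q\in\mathcal B}\Xi_Q\le2^{|\mathcal B|}$. Consequently,

$$
Y\in\mathcal E(2,1). \tag{2.9}
$$

Under Haar measure, all the $R_iu_i$ lie within angle $\sqrt t$ of a fixed direction with probability at least $(t/5)^n$. On that event $U(Ru)\le Cnt$. Hence, for every configuration,

$$
U(u)\le t\,[Y_Q+Cn\ln(1/t)]. \tag{2.10}
$$

The Gaussian part gives the sharp estimate. For fixed $\delta,n$ and small $t$, if $\bar\rho\ge\delta$ and $Y_Q\le t^{-1/10}$, then

$$
\Delta_Q\le\delta v_Q+(1+\delta)\frac{tI_n}{\bar\rho}+C_\delta t(Y_Q+1), \tag{2.11}
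$$

where $C_\delta$ does not depend on $n$.

In proving this, we let $O(\cdot)$ depend on $n$ and $\delta$. By (2.10), $U$ and $\Delta_Q$ are $O(t^{9/10})$. This settles the case $v_Q\ge t^{1/2}$.

Otherwise $\rho_i=\bar\rho+O(t^{1/4})$. The bound on $U$ then places every $u_i/\rho_i$ within $O(t^{9/20})$ of $e=u_Q/\rho_Q$. Write the component of $u_i/\rho_i$ orthogonal to $e$ as $\sqrt t\,\phi_i$. Then $\phi_i=O(t^{-1/20})$. Since $\sum_i\rho_i\phi_i=0$, the mean $\bar\phi$ is $O(t^{1/5})$. Thus

$$
\Delta_Q=\tfrac12t\bar\rho\,\Sigma+o(t),\qquad\Sigma=\frac1n\sum_i|\phi_i-\bar\phi|^2.
$$

For $\zeta=O(t^{-1/20})$, Taylor expansion gives

$$
U(Ru)/t=\tfrac12\bar\rho^2\langle\phi+\zeta\times e,\mathcal L(\phi+\zeta\times e)\rangle+o(1).
$$

With this quadratic form inserted, the integrand of the Gaussian part of $\Xi_Q$ is proportional to a Gaussian density. It has bounded covariance and center $O(|\phi|)$. A ball of radius $O(t^{-1/20})$ therefore carries at least half its mass. The unrestricted integral equals

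$$
\prod_{k\ge1}\frac1{1+\theta_k}\exp\frac{\gamma\bar\rho^4|\hat\phi_k|^2}{2n(1+\theta_k)},\qquad\theta_k=\frac{\gamma\bar\rho^2}{n\lambda_k}\le\delta,
$$

where $\hat\phi_k$ are the coefficients of $\phi$ in an orthonormal eigenbasis. It follows that

$$
Y_Q+2\ge\frac{\gamma\bar\rho^4\Sigma}{2(1+\delta)}-\gamma\bar\rho^2I_n .
$$

Solving for $\Sigma$ proves (2.11).

## III. RESULTS AND DISCUSSION

We begin with the chain and define

$$
\Phi(L)=S^2-\frac{2T}{\pi^2}\int_1^Lr^{-1-\epsilon}\,dr.
$$

We will show that $m_L^2$ follows $\Phi(L)_+$. The parameters are chosen in this order: $\delta$ small, then $n$ large, then $T$ and $\epsilon$ small. No relation between $T$ and $\epsilon$ is required.

**The initial scale.** Put $\ell=\lceil\beta^{3/2}\rceil$, $n_1=\lceil\beta^{1/20}\rceil$ and $L_0=n_1\ell$. For blocks $Q$ of length $L_0$ we claim

$$
S-\rho_Q\in\mathcal E(\beta^{-1/40},\beta^{-1/40}). \tag{3.1}
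$$

Divide $Q$ into blocks $B$ of length $\ell$. Let $\Theta_Q$ be the average over $B$ of $2\ell^{-2}\sum_{\{x,y\}\subset B}(S^2-\sigma_x\cdot\sigma_y)$. This dominates the average of $S^2-\rho_B^2$, so

$$
S-\rho_Q\le\Theta_Q/S+C\operatorname{avg}_B(\rho_B-S)_++\Delta_Q. \tag{3.2}
$$

For the first term we use a state-counting estimate of the kind in [18]. Let $\mathcal H_Q$ be the exchange energy inside $Q$. Then $\operatorname{Op}(\Theta_Q)\le2\mathcal H_Q/n_1$.

On an interval of length $l$, all couplings are at least $l^{-2}$. States of total spin $Sl-k$ therefore have energy at least $kS/(2l)$, and there are at most $(2Sl+1)l^k$ of them. Cutting $Q$ into intervals with $l$ of order $\beta^{9/10}$ gives

$$
\ln\operatorname{Tr}_Qe^{-\beta\mathcal H_Q/2}\le CL_0\beta^{-9/10}\ln\beta.
$$

Consider the convex function $\Psi(s)=\ln[Z^{-1}\operatorname{Tr}\exp(-\beta\mathcal H+s\sum_{\mathcal B}\mathcal H_Q)]$, which vanishes at $s=0$. The bonds leaving $Q$ are nonnegative and have total norm at most $CL_0^\epsilon\ln L_0$. Remove them from the numerator and the denominator. In the denominator, retain only the fully polarized state of $Q$. This yields

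$$
\Psi(\beta/2)\le C|\mathcal B|\,(\beta L_0^\epsilon\ln L_0+L_0\beta^{-9/10}\ln\beta).
$$

With $\lambda=\beta^{1/4}$, convexity gives $\Psi(2\lambda/n_1)\le\lambda|\mathcal B|\beta^{-1/30}$. Apply (2.5) to $\lambda\sum_{\mathcal B}\Theta_Q$, for which $w\le C\lambda/L_0$. We obtain $\Theta\in\mathcal E(2\beta^{-1/30},\beta^{-1/4})$.

For the second term, expansion at each site gives $\operatorname{Op}(e^{\sqrt\ell\,e\cdot u_B})\le Ce^{S\sqrt\ell}$ for every unit vector $e$. Averaging over $e$ gives $\operatorname{Op}(e^{\sqrt\ell(\rho_B-S)_+})\le C\sqrt\ell$. These operator bounds multiply over disjoint blocks. Hence $(\rho_B-S)_+\in\mathcal E(C\beta^{-3/4}\ln\beta,\beta^{-3/4})$.

For the third term, $\Delta_Q\le(2U)^{1/2}\le\beta^{-1/20}+2\beta^{1/20}U$. Use (2.9) and (2.10) with $n_1$ blocks and $t=\beta^{-1/6}$. They give $\Delta\in\mathcal E(C\beta^{-1/20},C\beta^{-1/20})$. Adding the three terms proves (3.1).

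**Lower bound at all scales.** Set

$$
L_k=n^kL_0,\qquad t_k=\max\{TL_k^{-\epsilon},(\beta/L_k)^{1/3}\},\qquad s_k=t_k^{1/20}.
$$

Then $t_k\le\beta^{-1/6}$, $s_0\ge\beta^{-1/40}$ and $s_{k+1}\ge n^{-1/60}s_k$. Define

$$
b_0=S-\delta-\delta(S+1)^2-\beta^{-1/40},\qquad b_{k+1}=b_k-\frac{(1+3\delta)t_k\ln n}{\pi^2b_k},
$$

and put $a_k=S-\delta-b_k$ and $X_Q=S-\rho_Q+\delta\rho_Q^2$. We show that $X\in\mathcal E(a_k,s_k)$ on blocks of length $L_k$, as long as the preceding $b_i$ are at least $\delta$. For $k=0$ this is (3.1).

Let $Q$ have length $L_{k+1}$, and let $\bar X_Q$ be the average of $X$ over its $n$ subblocks. Then

$$
\bar X\in\mathcal E(a_k,s_k/n),\qquad X_Q=\bar X_Q+\Delta_Q-\delta v_Q.
$$

If $\bar X_Q\le a_k+\delta$, then $\bar\rho\ge b_k$. Since $\Delta_Q\le S+1$ always holds, (2.11) gives

$$
\begin{aligned}
X_Q\le{}&\bar X_Q+(1+\delta)t_kI_n/b_k+C_\delta t_k(Y_Q+1)\\
&+(S+1)\big(\mathbf 1[Y_Q>t_k^{-1/10}]+\mathbf 1[\bar X_Q>a_k+\delta]\big).
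\end{aligned}
$$

Apply (2.9) and the four rules. The second parameter of the right side is at most

$$
\frac{s_k}{n}\Big(1+\frac{2(S+1)}\delta\Big)+C_\delta t_k+4(S+1)t_k^{1/10}\le s_{k+1}.
$$

The indicators contribute $o(t_k)$ to the first parameter, which is therefore at most

$$
a_k+(1+\delta)t_kI_n/b_k+(3C_\delta+1)t_k.
$$

By (2.7) this is at most $a_{k+1}$ for large $n$, because $C_\delta$ is independent of $n$. This completes the induction.

Now $b_{k+1}^2\ge b_k^2-2(1+3\delta)\pi^{-2}t_k\ln n$. Also $\sum_k(\beta/L_k)^{1/3}\le C\beta^{-1/6}$, and

$$
n^{-\epsilon}\le\frac{\Phi(L_k)-\Phi(L_{k+1})}{2\pi^{-2}TL_k^{-\epsilon}\ln n}\le1. \tag{3.3}
$$

Summing gives $b_k^2\ge\Phi(L_k)-C\delta$. In particular, the induction continues as long as $\Phi(L_k)$ exceeds a fixed multiple of $\delta$. Since $\mathbb E\rho_Q\ge S-a_k\ge b_k$, we conclude, after enlarging $C$, that

$$
(\mathbb E\rho_Q)^2\ge\Phi(L_k)-C\delta,\qquad|Q|=L_k. \tag{3.4}
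$$

This holds for all $k$, all $N\ge L_k$ and all $h\in[0,1]$. It therefore holds in every limit state.

**Upper bound at all scales.** In a limit state, take $Q=\{1,\dots,nL\}$ and

$$
g_j(x)=\sqrt2\sin(qx)\,\mathbf 1_Q(x),\qquad q=\frac{\pi j}{nL},\qquad\delta^{-2}\le j\le\delta n/5.
$$

These functions are orthonormal for $[\,\cdot\,]_Q$. Their oscillation on each subblock is at most $\delta$, and the associated $f_j$ satisfy $[f_j^2]\ge1-C\delta$. Bessel's inequality gives $\sum_j|[f_j\sigma]|^2\le v_Q$.

The bonds leaving $Q$ contribute at most $C|Q|^\epsilon(1+\ln j)$ to $D(g_j)$. Since $G\ge0$, the bonds inside $Q$ contribute at most

$$
|Q|^{1+\epsilon}\sum_{r\ne0}\frac{1-\cos qr}{r^2}\,G(r).
$$

Let $\hat G$ be the positive spectral measure of $G$. For $|k|\le\pi$,

$$
\sum_{r\ne0}\frac{(1-\cos qr)\cos kr}{r^2}=\pi(q-|k|)_+-\frac{q^2}2 .
$$

The sum over $r$ involving $G$ is thus at most $\pi q\,\hat G([-q,q])$. The Fejér representation of $m_L^2$ gives $\hat G([-q,q])\le m_L^2/(1-q^2L^2)$. Altogether,

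$$
D(g_j)\le(nL)^\epsilon\pi^2j\,(m_L^2+C\delta).
$$

Write $\Phi_k=\Phi(L_k)$ and suppose $\Phi_{k+1}\ge\sqrt\delta$. For large $n$, $\sum_j1/j\ge(1-\delta)\ln n$. Thus (2.6), (3.3) and (3.4) give

$$
m_{L_k}^2-m_{L_{k+1}}^2\ge(1-C\delta)(\Phi_k-\Phi_{k+1})\frac{\Phi_{k+1}-C\delta}{m_{L_k}^2+C\delta}. \tag{3.5}
$$

If the hypothesis of (2.6) fails, (3.5) still holds. Its left side is then at least $\delta^{9/2}/2$, while its right side is $O(T\ln n)$.

Put $\xi_k=m_{L_k}^2-\Phi_k+C_1\delta$, with $C_1$ large. By (3.4), $\xi_k\ge0$, and we may take the denominator in (3.5) to be at least $\Phi_k$. Then

$$
\xi_{k+1}\le\xi_k\Big(1+\frac{\Phi_k-\Phi_{k+1}}{\Phi_k}\Big)\le\xi_k\frac{\Phi_k}{\Phi_{k+1}}.
$$

Since $m_L^2\le S^2+C/L$, we have $\xi_0\le C\delta$. Hence $\xi_k\le C\sqrt\delta$ while $\Phi_k\ge\sqrt\delta$. Beyond that scale, monotonicity gives $m_{L_k}^2\le C\sqrt\delta$.

Other lengths follow from $m_L\le m_{L'}+(S+1)L'/L$ for $L\ge L'$, taking $n\ge1/\delta$. Since $\delta$ is arbitrary, uniformly over limit states,

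$$
\sup_{L\ge\beta}\,|m_L^2-\Phi(L)_+|\longrightarrow0\qquad\text{as }(T,\epsilon)\to(0,0). \tag{3.6}
$$

This includes $p=2$, where order is lost at $\ln L\simeq\pi^2S^2/(2T)$. The same exponent occurs in the susceptibility of the quartic spin-wave theory [19]. For $S=\frac12$ it also occurs in Haldane's exact susceptibility [20].

**Spontaneous magnetization.** Take $h=0$ and $N=L_k\to\infty$ in (3.4). We use Griffiths' argument [21]. If $j$ is the total spin quantum number, then

$$
Z(h)/Z(0)\ge\langle e^{\beta hj}\rangle_0/(2SN+1).
$$

Since $j\le SN$, this implies $M^2\ge\liminf N^{-2}\langle\mathbf S_\Lambda^2\rangle_0\ge\Phi(\infty)-C\delta$. On the other hand, $M\le\inf_Lm_L$ in a suitable limit state. With (3.6), we obtain

$$
M^2=\Big(S^2-\frac{2T}{\pi^2\epsilon}\Big)_++o(1)\qquad\text{as }(T,\epsilon)\to(0,0),\quad\epsilon>0. \tag{3.7}
$$

**Exact vanishing of the magnetization.** To locate $T_c^+$ we need $M=0$, rather than $M=o(1)$. The following recursion holds for $d=1,2$ and all $T$. We work in a limit state with $m_L\ge M$.

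Fix a small constant $\delta$ and an integer $n_0\ge4\pi/\delta$. Put

$$
\ell_k=n_0^k,\qquad z_k=\ell_k^\epsilon m_{\ell_k}^2,\qquad\kappa_k=\sum_{i=0}^kn_0^{(d-2)(k-i)}z_i.
$$

On a cube of side $\ell_{k+1}$, take $g=\prod_{\alpha=1}^d\sin(2\pi x_\alpha/\ell_{k+1})$. Positivity of $G$ gives $\sum_{|r|_\infty\le l}G(r)\le Cl^dm_{2l}^2\le Cl^dm_l^2$. Summing over shells, and using $m_{\ell_i}\le m_{\ell_k}$ for $i>k$, we find

$$
D(g)\le C\ell_k^d\sum_{r\ne0}|r|^{-p}G(r)\min(1,|r|^2/\ell_k^2)\le C\kappa_k.
$$

Either the hypothesis of (2.6) fails, or (2.6) and (2.4) apply with $[f^2]\ge2^{-d}-\delta^2$. In both cases,

$$
m_{\ell_k}^2\ge m_{\ell_{k+1}}^2\,[1+c\min(1,T/\kappa_k)].
$$

There are therefore constants $c_0,c_1>0$ such that, for small $\epsilon>0$,

$$
\kappa_k\le c_0T/\epsilon\quad\Longrightarrow\quad z_{k+1}\le z_k\,[1-c_1\min(1,T/\kappa_k)]. \tag{3.8}
$$

**Critical temperature of the chain.** Here $\kappa_{k+1}=\kappa_k/n_0+z_{k+1}$. Suppose that $\kappa_k\le c_0T/(2\epsilon)$ for one $k$. By (3.8) and induction, $z_i\le z_k$ and $\kappa_i\le c_0T/\epsilon$ for all $i\ge k$. Then $M^2\le z_k\ell_i^{-\epsilon}\to0$, so $M=0$.

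Since $\kappa_0=(S+1)^2$, this criterion holds at $k=0$ when $T\ge A\epsilon$, for a large constant $A$. Together with (3.7), this proves (1.3).

Now fix $\eta>0$ and let $(1+\eta)\pi^2S^2\epsilon/2\le T\le A\epsilon$. Let $k_1$ be the first index with $\ell_{k_1}^\epsilon\ge1+1/\eta$, and put $k=k_1+\lceil\epsilon^{-1/2}\rceil$. Then $\Phi(\ell_{k_1})\le0$, and $\ell_{k_1}\ge\beta$ for small $\epsilon$.

The $z_i$ with $i\le k$ are bounded in terms of $\eta$. By (3.6), those with $k_1\le i\le k$ tend to zero uniformly as $\epsilon\to0$. Thus $\kappa_k\to0$, while $T/\epsilon$ is bounded below, and the criterion gives $M=0$. Conversely, (3.7) gives $M>0$ for all $T\le(1-\eta)\pi^2S^2\epsilon/2$ once $\epsilon$ is small. Restoring $J_0$,

$$
T_c^\pm=\frac{\pi^2}{2}J_0S^2(2-p)\,[1+o(1)], \tag{3.9}
$$

which is (1.2).

This is the value suggested by Kosterlitz's one-loop flow [4] for classical three-component spins of length $S$. The Green's function estimate [11] equals it times $2(S+1)/(3S)$. That estimate is twice too large for $S=\frac12$, and is asymptotically correct only for $S=2$.

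The modified spin-wave estimate [10] is twice too large for every $S$. It is the point where the tangent at $T=0$ to the limiting curve $S\sqrt{1-T/T_c}$ reaches zero. The curve bends because the exchange between distant blocks is weakened by the square of their remaining magnetization.

**Two dimensions.** Here $\kappa_{k+1}=\kappa_k+z_{k+1}$ and $\kappa_k\ge z_0=(S+1)^2$. Put $T'=\min(T,1)$ and suppose $M>0$. Then $z_k\ge M^2$, so there is a first index $k_*$ with $\kappa_{k_*}>c_0T'/\epsilon$. For $k<k_*$, (3.8) gives

$$
z_k-z_{k+1}\ge c_1T'\frac{z_{k+1}}{\kappa_k}\ge c_1T'\ln\frac{\kappa_{k+1}}{\kappa_k}.
$$

Summing over $k<k_*$ yields

$$
(S+1)^2\ge c_1T'\ln\frac{c_0T'}{(S+1)^2\epsilon}.
$$

This inequality is trivially true if $k_*=0$. It forces $T'\le C/\ln(1/\epsilon)$, as one sees by treating $T'\le\sqrt\epsilon$ and $T'>\sqrt\epsilon$ separately. For small $\epsilon$ we then have $T'=T$, which proves (1.4).

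The Curie temperature therefore tends to zero as $p\uparrow4$. The discontinuity reported in [11] does not occur in the model.

## IV. CONCLUSION

We have determined the leading asymptotics of the Curie temperature of the long-range quantum Heisenberg chain as $p\uparrow2$, for every spin. We have also obtained the limiting magnetization at all temperatures and the block magnetization at all large scales. In two dimensions, the Curie temperature vanishes at least logarithmically as $p\uparrow4$.

The square-root law is a limit in $p$ and does not determine the critical exponent at fixed $p$. A lower bound matching (1.4) is not proved here. In two dimensions all shorter scales contribute comparably to the stiffness $\kappa_k$, whereas our lower-bound argument uses only bonds near the current scale.
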